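\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\Coker}{Coker}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\calC}{\mathcal C}
\newcommand{\calI}{\mathcal I}
\newcommand{\calP}{\mathcal P}
\newcommand{\calS}{\mathcal S}
\newcommand{\calY}{\mathcal Y}
\newcommand{\uHom}{\underline{\Hom}}
\newcommand{\oHom}{\overline{\Hom}}
\newcommand{\uO}{\underline O}
\newcommand{\oO}{\overline O}
\newcommand{\uQ}{\underline Q}
\newcommand{\oQ}{\overline Q}

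\begin{document}

\title{The Branching of Auslander-Reiten Components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the orbit graph of every Auslander-Reiten component of an artin algebra is a finite graph with finitely many rays attached. This completes the classification of the regular components with infinitely many $\tau$-orbits. It also shows that a regular component with infinitely many modules of the same length has shape $\ZZ A_\infty$, and it restricts the components of the bounded derived category of any finite poset.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the shapes that a component of an Auslander-Reiten quiver can have. We treat the module category of an arbitrary artin algebra $\Lambda$, and also the bounded derived category when $\Lambda$ is a finite dimensional algebra of finite global dimension, such as the incidence algebra of a finite poset. The invariant we study is the \textit{orbit graph} of a component. Its vertices are the orbits of the Auslander-Reiten translate $\tau$, and two orbits are joined when an irreducible morphism connects them.

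By work of Happel, Preiser and Ringel \cite{HPR} and of Zhang \cite{Zha}, a regular component is either a tube or has the form $\ZZ\Delta$ for a valued quiver $\Delta$. Deciding which $\Delta$ occur is one of the questions about components that go back to Ringel's Durham lectures \cite{Rin}; see also the survey \cite{Liu2}. Crawley-Boevey and Ringel \cite{CBR} realized every infinite symmetrizable $\Delta$ that consists of a finite part and finitely many rays. Restrictions in the other direction have been obtained under extra hypotheses: for group algebras by Webb \cite{Web}, for modules of finite complexity over self-injective algebras by Kerner and Zacharia \cite{KZ}, and for generalized standard components by Skowro\'nski \cite{Sko}. For derived categories there are restrictions in the presence of periodicity or of an (extended) Dynkin component \cite{Sch,DPW1,Pen}. On the other hand, Diveris, Purin and Webb \cite{DPW2} showed by their method of clamping that the derived category of a poset can have components with as many branch points as we please.

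Our main result is that, with no hypothesis on the algebra or the component, there are never infinitely many branch points in a component of the module category. \textit{Every orbit graph is a finite graph with finitely many rays attached.} In particular, the examples of Crawley-Boevey and Ringel account for all shapes $\ZZ\Delta$ of regular components with $\Delta$ infinite. The result is quantitative: when $\Delta$ is infinite, the number of its branch points and rays is bounded by a fixed power of the length of $\Lambda$.

The method is as follows. Near a branch point, the $\tau$-translates of a suitable irreducible morphism change from being surjective to being injective. The kernel of the last surjective translate embeds in a module that depends only on $\Lambda$. After an adjustment, the kernels belonging to distant branch points supply independent elements of one such module, and this bounds their number. We draw on the subadditive functions of \cite{HPR}, and on Auslander and Reiten's lifting property of irreducible morphisms, whose force for kernels was shown by Brenner \cite{Bre} and Krause \cite{Kra}.

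Section 2 contains the results on irreducible morphisms. In Section 3 we single out the branch points that cause exponential growth, which we call \textit{hubs}, and in Section 4 we count them. The theorem on shapes, Theorem~\ref{shape}, and the classification are deduced in Section 5.

In Section 6 we turn to Ringel's question of whether a component has only finitely many modules of each length. Liu and Schulz \cite{LS} gave a counterexample. We show that among regular components a counterexample must have shape $\ZZ A_\infty$.

Section 7 transfers the theorem on shapes to bounded derived categories, where it holds up to shift, and in particular to posets. We do not address which finite $\Delta$ occur, or exactly which graphs are realized by posets.

The background we use from Auslander-Reiten theory can be found in \cite{ARS}, and for derived categories in \cite{Hap}.

\section{Irreducible morphisms and their translates}

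Let $\Lambda$ be an artin algebra over a commutative artinian ring $R$, with radical $J$ and standard duality $D$. Modules are finitely generated. We write $|M|$ for the length of $M$ over $R$, and put $\ell=|\Lambda|$. We may assume that $\ell\ge2$.

An indecomposable module $X$ is \textit{stable} if $\tau^nX\ne0$ for all $n\in\ZZ$. A \textit{stable component} is a connected component of the full subquiver of the Auslander-Reiten quiver on the stable modules. A component of the whole quiver is \textit{regular} if all its modules are stable. For stable $X$, let $e(X)$ be the sum of the stable summands of the middle term of the Auslander-Reiten sequence ending at $X$, and let $\alpha(X)$ be the number of indecomposable summands of $e(X)$, counted with multiplicity. We have $e(\tau X)=\tau e(X)$.

A stable component containing a $\tau$-periodic module is finite or is a tube $\ZZ A_\infty/\langle\tau^n\rangle$, by \cite{HPR}. Every other stable component has the form $\ZZ\Delta$, where $\Delta$ is a connected, locally finite valued quiver without oriented cycles, by \cite{Zha} or \cite{Liu1}. We identify the vertices of $\Delta$ with the $\tau$-orbits. Since $\ZZ\Delta$ has no oriented cycles, no arrow joins two modules of the same orbit, and two summands of $e(X)$ that lie in the same orbit are isomorphic.

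\begin{lemma}\label{elementary}
\begin{enumerate}
\item For every module $M$ we have $|\tau^{\pm1}M|\le\ell^2|M|$. If two stable modules are joined by an arrow, the ratio of their lengths is at most $1+\ell^2$. For stable $X$ we have $\alpha(X)\le\ell^5$.
\item At most $2\ell$ stable $\tau$-orbits contain a module joined by an arrow to a non-stable module.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In a minimal projective presentation $P_1\to P_0$ of $M$, the module $P_0$ has at most $|M|$ indecomposable summands, so $P_1$ has at most $\ell|M|$. Thus $\tau M$ embeds in an injective module of length at most $\ell^2|M|$. The argument for $\tau^{-1}$ is dual. It follows that the middle term of the Auslander-Reiten sequence starting or ending at $X$ has length at most $(1+\ell^2)|X|$. This gives the second statement, and also $\alpha(X)\le(1+\ell^2)^2\le\ell^5$.

(2) Translating the arrow until its non-stable end is projective or injective, we find that the stable orbit contains a summand of $\rad P$ for an indecomposable projective $P$, or of $I/\Soc I$ for an indecomposable injective $I$.
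\end{proof}

We write $\uHom$ and $\oHom$ for morphisms modulo those that factor through a projective or an injective module, respectively. Recall that $\tau$ is an equivalence from the first of these quotient categories to the second. For stable $X$ we put
$$X_t=\tau^{-t}X\qquad(t\in\ZZ),$$
and subscripts on stable modules always have this meaning. Given a morphism $f:E\to X$ between stable modules, we choose morphisms $f_t:E_t\to X_t$ with $f_0=f$ and $\tau(\underline{f_{t+1}})=\overline{f_t}$. If $f$ is irreducible then so is each $f_t$. An irreducible morphism between indecomposable modules is injective or surjective, and the lengths of the two modules decide which. It remains irreducible when we add an element of $\rad^2$.

For $f:E\to X$ we define a covariant and a contravariant functor by
\begin{align*}
O_f(Y)&=\Coker\big(\Hom(X,Y)\to\Hom(E,Y)\big),\\
Q_f(Y)&=\Coker\big(\Hom(Y,E)\to\Hom(Y,X)\big).
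\end{align*}
Replacing $\Hom$ by $\uHom$ or $\oHom$ gives quotient functors $\uO_f,\uQ_f$ and $\oO_f,\oQ_f$. Note that $O_f=\oO_f$ if $f$ is injective, and $Q_f=\uQ_f$ if $f$ is surjective.

\begin{proposition}\label{dichotomy}
Let $f:E\to X$ be an irreducible morphism between stable modules.
\begin{enumerate}
\item Suppose that $f$ is surjective, with kernel $\iota:K\to E$. If $\sigma:K\to Y$ does not extend to $E$, then $\iota$ factors through $\sigma$, and so $\sigma$ is injective. Naturally in $Y$,
$$\Hom(K,Y)/\Hom(E,Y)\iota\cong D\oQ_{f_{-1}}(Y).$$
\item Suppose that $f$ is injective, with cokernel $\pi:X\to B$. If $w:Y\to B$ does not lift to $X$, then $\pi$ factors through $w$. Naturally in $Y$,
$$\Hom(Y,B)/\pi\Hom(Y,X)\cong D\uO_{f_1}(Y).$$
\end{enumerate}
\end{proposition}

\begin{proof}
The factorization statements are the lifting property of irreducible morphisms \cite[V.5]{ARS}. In (1), the left side of the isomorphism is the kernel of $\Ext^1(X,Y)\to\Ext^1(E,Y)$. By the Auslander-Reiten formula $\Ext^1(A,Y)\cong D\oHom(Y,\tau A)$, this kernel is dual to $\oQ_{f_{-1}}(Y)$. Part (2) follows in the same way from $\Ext^1(Y,A)\cong D\uHom(\tau^{-1}A,Y)$.
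\end{proof}

The translate is not a functor on the module category, so some care is needed in moving information along a $\tau$-orbit. The next lemma says that we can move it forwards along injections.

\begin{lemma}\label{transfer}
Let $f:E\to X$ be a morphism between stable modules such that $f_t$ is injective for all $t\ge1$. Let $\phi:Y'\to Y$ be a morphism, where $Y$ is stable and $Y'$ is stable or zero. If $\oO_f(\phi)$ is not surjective, then $\uO_{f_s}(\phi_s)$ is not surjective for any $s\ge1$.
\end{lemma}

\begin{proof}
For $s\ge0$, the equivalence $\tau^{-1}$ identifies $\Coker\oO_{f_s}(\phi_s)$ with $\Coker\uO_{f_{s+1}}(\phi_{s+1})$. The latter is a quotient of $\Coker O_{f_{s+1}}(\phi_{s+1})$, which equals $\Coker\oO_{f_{s+1}}(\phi_{s+1})$ because $f_{s+1}$ is injective. The result follows by induction.
\end{proof}

We now compare an irreducible injection with an irreducible surjection that may lie anywhere else in the quiver.

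\begin{proposition}\label{comparison}
Let $f:E\to X$ be an irreducible injection between stable modules. Let $\phi:Y'\to Y$ be an irreducible surjection between indecomposable modules, with $Y'\not\cong X$. Then $\uO_{f_1}(\phi)$ is surjective.
\end{proposition}

\begin{proof}
Let $\pi:X\to B$ be the cokernel of $f$. By Proposition~\ref{dichotomy}(2) we must show that if $w:Y\to B$ does not lift to $X$, then neither does $w\phi$. Suppose that $w\phi=\pi x$ with $x:Y'\to X$. Since $w$ does not lift, $\pi=wy$ for some $y:X\to Y$, and $y$ is not an isomorphism. Nor is $x$ an isomorphism. Thus $\phi-yx$ is irreducible, and it is surjective because $|Y'|>|Y|$. But $w(\phi-yx)=0$, so $w=0$, a contradiction.
\end{proof}

The last two results of this section provide the module in which we shall count, and the means of counting.

\begin{proposition}\label{test}
Let $g:V\to W$ be an irreducible surjection between stable modules, with kernel $K$. Suppose that $g_r$ is injective for some $r\ge1$, and take $r$ least. Then some morphism $K\to\tau^rJ$ does not extend to $V$.
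\end{proposition}

\begin{proof}
We first show that $Q_{g_{r-1}}(J)\ne0$. Otherwise $\Hom(J,g_{r-1})$ is surjective, and hence so is $\Ext^1(\Lambda/J,g_{r-1})$. Extend $g_{r-1}$ to a morphism between minimal injective copresentations of $V_{r-1}$ and $W_{r-1}$. Its component in degree $1$ induces $\Ext^1(\Lambda/J,g_{r-1})$ on socles. A morphism between injective modules that is surjective on socles is a split epimorphism. Applying the inverse Nakayama functor and taking cokernels, we obtain a surjection $V_r\to W_r$. This is impossible, since $|V_r|<|W_r|$.

For $0\le i<r$ the morphism $g_i$ is surjective, so for every module $Y$ we have
$$Q_{g_i}(Y)=\uQ_{g_i}(Y)\cong\oQ_{g_{i-1}}(\tau Y),$$
and the last term is a quotient of $Q_{g_{i-1}}(\tau Y)$. Taking $i=r-1,\ldots,0$ in turn gives $\oQ_{g_{-1}}(\tau^rJ)\ne0$. Now apply Proposition~\ref{dichotomy}(1).
\end{proof}

\begin{proposition}\label{counting}
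For $1\le a\le p$, let $\iota^a:K^a\to V^a$ be the kernel of an irreducible surjection between stable modules, and let $0\ne x^a\in K^a$. Let $Z$ be a module. Suppose that
\begin{enumerate}
\item for $a\ne b$, every morphism $V^a\to V^b$ kills $x^a$, and
\item for each $a$, some morphism $K^a\to Z$ does not extend to $V^a$.
\end{enumerate}
Then $p\le|Z|$.
\end{proposition}

\begin{proof}
Call $\sigma:K^a\to Y$ \textit{large} if $\iota^a$ factors through it. We claim that in no module $Y$ is there a relation
$$\sum_{a\in A}\sigma^a(y^a)=0,$$
where $0\ne y^a\in Rx^a$ and $\sigma^a:K^a\to Y$, and at least one $\sigma^a$ is large.

Take such a relation with $A$ as small as possible. After composing with a morphism we may assume, for some $a$, that $Y=V^a$ and $\sigma^a=\iota^a$. If every $\sigma^b$ with $b\ne a$ extends to $V^b$, then $\sigma^b(y^b)=0$ by (1), and so $y^a=0$, which is false. Hence some $\sigma^b$ with $b\ne a$ is large, by Proposition~\ref{dichotomy}(1). Write $\iota^b=s\sigma^b$ with $s:V^a\to V^b$. Since $s$ kills $y^a$, applying $s$ gives a shorter relation in which $s\sigma^b$ is large. This proves the claim.

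The morphisms $\sigma^a:K^a\to Z$ given by (2) are large. By the claim, the $R$-submodules $\sigma^a(Rx^a)$ of $Z$ are non-zero and their sum is direct.
\end{proof}

\section{Hubs}

In this section and the next, the stable modules we consider lie in components $\ZZ\Delta$ with $\Delta$ \textit{infinite}.

Let $m$ be a function from modules to non-negative integers that is additive on direct sums. We say that $m$ is \textit{subadditive at} a stable module $V$ if
$$m(\tau V)+m(V)\ge m(e(V)).$$
Length is subadditive at every stable module. We obtain other examples from functors. Here $\rad^\infty$ is the intersection of the powers of the radical of the module category. For a given pair of modules it agrees with $\rad^n$ for all large $n$.

\begin{lemma}\label{functors}
Let $A$ be a module, $\calY$ a class of indecomposable modules and $V$ a stable module.
\begin{enumerate}
\item Let $G$ be the subfunctor of $\Hom(A,-)$ generated by some morphisms from $A$ to modules in $\calY$, possibly together with $\rad^\infty(A,-)$. If $V\notin\calY$ then $|\Hom(A,-)/G|$ is subadditive at $V$.
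\item The same holds for the corresponding quotients of $\Hom(-,A)$, provided that $\tau V\notin\calY$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0\to\tau V\to U\xrightarrow{\beta}V\to0$ be the Auslander-Reiten sequence. Every morphism from a module in $\calY$ to $V$ lifts through $\beta$, and $\rad^\infty(A,V)=\beta\rad^\infty(A,U)$. Hence $G(V)=\beta G(U)$. With $F=\Hom(A,-)/G$, it follows that $F(\tau V)\to F(U)\to F(V)$ is exact, and this proves (1). Part (2) is dual.
\end{proof}

\begin{lemma}\label{branch}
Suppose that $\alpha(X)\ge3$, and let $E$ be an indecomposable summand of $e(X)$. If $m$ is subadditive at $X_t$, at $X_{t+1}$, and at $V_{t+1}$ for every indecomposable summand $V$ of $e(X)$, then
$$m(E_t)+m(E_{t+1})\le m(X_{t-1})+m(X_{t+1}).$$
\end{lemma}

\begin{proof}
Let $E\oplus V\oplus V'$ be a summand of $e(X)$ with $V$ and $V'$ indecomposable. Subadditivity at $V_{t+1}$ gives $m(V_t)+m(V_{t+1})\ge m(X_t)$, and likewise for $V'$. Adding the inequalities at $X_t$ and $X_{t+1}$, we obtain
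$$m(X_{t-1})+2m(X_t)+m(X_{t+1})\ge m(E_t)+m(E_{t+1})+2m(X_t).\qedhere$$
\end{proof}

Let $T$ be a finite tree with a root $o$, and call a vertex even or odd according to its distance from $o$. We say that $T$ \textit{grows from} $X$ if there are stable modules $V^v$, indexed by the vertices of $T$, with the following properties. We have $V^o=X$, and the sum of the $V^w$ over the neighbors $w$ of $v$ is a summand of $e(V^v)$ if $v$ is even, and of $\tau^{-1}e(V^v)$ if $v$ is odd.

We call $X$ a \textit{hub} if one of the following two trees grows from it, rooted at its center: the star whose arms have $1,1,1,2$ edges, or the star whose arms have $1,2,6$ edges. We call $X$ a \textit{fork} if $\alpha(X)=3$ and two of the three summands $L$ of $e(X)$ have $\alpha(L)=1$. Both properties depend only on the vertex of the valued graph of $\Delta$ given by $X$.

\begin{lemma}\label{hub-or-fork}
If $\alpha(X)\ge3$ then $X$ is a hub or a fork.
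\end{lemma}

\begin{proof}
Since $\Delta$ is infinite, connected and locally finite, an infinite path of distinct vertices starts at the orbit of $X$. This provides one arm as long as we wish. If $\alpha(X)\ge4$, three further summands of $e(X)$ complete the first star. If $\alpha(X)=3$ and $X$ is not a fork, one of the two further summands has $\alpha\ge2$, and we obtain the second star.
\end{proof}

\begin{lemma}\label{growth}
There are absolute constants $j\ge1$ and $\epsilon>0$ with the following property. Let $X$ be a hub, and let $m$ be subadditive at all translates of the modules $V^v$ in its star. Then for every $t$ there is an $s$ with $|s-t|\le j$ and $m(X_s)\ge(1+\epsilon)m(X_t)$.
\end{lemma}

\begin{proof}
Put $m_v(t)=m(V^v_t)$, and let $A$ be the adjacency matrix of the star. Subadditivity gives
\begin{align*}
m_v(t-1)+m_v(t)&\ge\textstyle\sum_wA_{vw}m_w(t)\quad\text{for $v$ even},\\
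m_v(t)+m_v(t+1)&\ge\textstyle\sum_wA_{vw}m_w(t)\quad\text{for $v$ odd}.
\end{align*}
So $m_v(t-1)+2m_v(t)+m_v(t+1)\ge\sum_w(A^2)_{vw}m_w(t)$ for $v$ even. Iterating, we get
$$\sum_{i=-j}^j\binom{2j}{j+i}m_o(t+i)\ge(A^{2j})_{oo}\,m_o(t)$$
for every $j$. The two stars properly contain $\tilde D_4$ and $\tilde E_8$, so their spectral radii exceed $2$. By the Perron-Frobenius theorem we can choose $j$ with $(A^{2j})_{oo}\ge4^j+1$ for both of them. The binomial coefficients sum to $4^j$, so we may take $\epsilon=4^{-j}$.
\end{proof}

Let $X$ be a hub, and let $\calS(X)$ be the union of the $\tau$-orbits at distance at most $6$ from that of $X$ in $\Delta$. It contains the star of $X$ and all summands of $e(X)$. Let $\calI$ be the ideal of the module category generated by $\rad^\infty$ and the identity morphisms of the indecomposable modules outside $\calS(X)$. Put $H=\Hom/\calI$. This has three properties.

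First, $|H(V_t,W_t)|=|H(V,W)|$ for $V,W\in\calS(X)$. Indeed, $\calI$ contains the morphisms that factor through projective or injective modules, and the equivalence $\tau$ preserves both the infinite radical and the set $\calS(X)$. Second, $H(X,X)\ne0$, while $H(X,X_t)=0$ for $t<0$. This is because modulo $\rad^\infty$ a non-isomorphism between indecomposables is a sum of composites of irreducible morphisms, and $\ZZ\Delta$ has no path from $X$ to $X_t$. Third, $|H(X,-)|$ is subadditive at every module of $\calS(X)$, by Lemma~\ref{functors}.

Fix an irreducible morphism $f:E\to X$ with $E$ stable, and put
$$h(t)=|H(X,X_t)|,\qquad c(t)=h(t)-|H(X,E_t)|,\qquad \mu(t)=\max_{s\le t}h(s).$$
By the first property,
\begin{equation}\label{cokernel-bound}
|\oQ_{f_t}(X_i)|\ge|H(X_i,X_t)/f_tH(X_i,E_t)|\ge c(t-i).
\end{equation}

\begin{lemma}\label{flux}
For $t\ge0$ we have $\mu(t+j)\ge(1+\epsilon)\mu(t)>0$, and there is an $s$ with $t<s\le t+j+1$ and $c(s)\ge\epsilon\mu(t)/2j$.
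\end{lemma}

\begin{proof}
Apply Lemma~\ref{growth} at a point where the maximum $\mu(t)$ is attained. We obtain $t'\le t+j$ with $h(t')\ge(1+\epsilon)\mu(t)$, and necessarily $t'>t$. Lemma~\ref{branch} says that $c(s)+c(s+1)\ge h(s)-h(s-1)$ for all $s$. Summing over $t<s\le t'$, we find at most $2j$ values of $c$ in the stated range whose sum is at least $\epsilon\mu(t)$.
\end{proof}

\begin{proposition}\label{eventually}
Let $X$ be a hub and let $f:E\to X$ be irreducible, with $E$ stable.
\begin{enumerate}
\item The morphism $f_t$ is injective for all large $t$.
\item For each module $Y$ we have $\uO_{f_t}(Y)=0$ for all large $t$.
\item For a suitable choice of $E$, some $f_t$ is surjective.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U=X_0\oplus\cdots\oplus X_j$. By \eqref{cokernel-bound} and Lemma~\ref{flux}, for $t>j$ we have
$$|\oQ_{f_t}(U)|\ge\max_{t-j\le s\le t}c(s)\ge\epsilon\mu(t-j-1)/2j,$$
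and this tends to infinity with $t$.

(1) Suppose that $f_t$ is surjective with kernel $K$, and take $0\ne x\in K$. By Proposition~\ref{dichotomy}(1), a morphism $K\to U$ that kills $x$ extends to $E_t$. Evaluation at $x$ therefore shows that $|U|\ge|\oQ_{f_{t-1}}(U)|$. This bounds $t$.

(2) Suppose that $f_{t-1}$ is injective, with cokernel $\pi$, and that $\uO_{f_t}(Y)\ne0$. By Proposition~\ref{dichotomy}(2), $\pi$ factors through $Y$. Hence
$$|\Hom(U,Y)|\ge|\pi\Hom(U,X_{t-1})|=|Q_{f_{t-1}}(U)|\ge|\oQ_{f_{t-1}}(U)|.$$
Again this bounds $t$.

(3) An infinite path in $\Delta$ gives stable modules $V^0=X,V^1,V^2,\ldots$ with arrows $V^{i+1}\to V^i$, such that $V^{i+1}\oplus\tau V^{i-1}$ is a summand of $e(V^i)$ for $i\ge1$. Thus
$$|V^{i+1}_t|-|V^i_t|\le|V^i_{t-1}|-|V^{i-1}_{t-1}|.$$
Take $E=V^1$. If every $f_t$ were injective, induction would give $|V^{i+1}_t|<|V^i_t|$ for all $i$ and $t$, which is impossible.
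\end{proof}

By an \textit{anchor} we mean an irreducible surjection $f:E\to X$, with $E$ stable and $X$ a hub, such that $f_t$ is injective for all $t\ge1$. Proposition~\ref{eventually} shows that every $\tau$-orbit of hubs contains the target of an anchor.

\section{The number of hubs}

Anchors give a preferred origin in each orbit of hubs. We show first that these origins are compatible: the functor attached to one anchor vanishes on the orbit of another until just before its origin.

Call a stable module \textit{interior} if no module in its orbit is joined by an arrow to a non-stable module. We say that an anchor $f:E\to X$ is \textit{of the first kind} if every irreducible morphism from $X_1$ to an indecomposable module is surjective. Otherwise it is \textit{of the second kind}.

\begin{proposition}\label{delay}
Let $f:E\to X$ and $f':E'\to X'$ be anchors such that $\calS(X)$ and $\calS(X')$ are disjoint.
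\begin{enumerate}
\item We have $\oO_f(X'_t)=0$ for all $t\le-3$.
\item If $X'$ is interior and $f'$ is of the first kind, then $\oO_f(E')=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $m=|\oO_f(-)|$. The functor $\oO_f$ is the quotient of $\Hom(E,-)$ by $f$ and the morphisms to injective modules. By Lemma~\ref{functors}, $m$ is subadditive at every module of $\calS(X')$.

(1) If $t<0$ and $m(X'_t)\ne0$, then Lemma~\ref{transfer}, applied to $0\to X'_t$, gives $\uO_{f_{-t}}(X')\ne0$. By Proposition~\ref{eventually}(2) it follows that $m(X'_t)=0$ for all sufficiently negative $t$.

Now let $t\le-2$ and put $s=-t$. Then $f_{s-1}$ is injective and $f'$ is surjective, so $\uO_{f_s}(f')$ is surjective by Proposition~\ref{comparison}. By Lemma~\ref{transfer}, $\oO_f(f'_t)$ is surjective, and so $m(X'_t)\le m(E'_t)$. For $t\le-3$, Lemma~\ref{branch} now gives
$$m(X'_t)+m(X'_{t+1})\le m(E'_t)+m(E'_{t+1})\le m(X'_{t-1})+m(X'_{t+1}).$$
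Thus $m(X'_t)\le m(X'_{t-1})$ for all $t\le-3$, and (1) follows.

(2) Suppose that $m(X'_t)\ne0$ for some $t\le0$, and take $t$ least. Since $X'$ is interior, $e(X'_t)$ is the whole middle term of the Auslander-Reiten sequence ending at $X'_t$, and every morphism $E\to X'_t$ lifts to it. So $m(V)\ne0$ for some indecomposable summand $V$ of $e(X'_t)$. Let $\phi:X'_{t-1}\to V$ be irreducible. Then $\oO_f(\phi)$ is not surjective, since $m(X'_{t-1})=0$.

Put $s=2-t\ge2$. By Lemma~\ref{transfer}, $\uO_{f_s}(\phi_s)$ is not surjective. But $f_{s-1}$ is injective, and $\phi_s:X'_1\to V_s$ is surjective because $f'$ is of the first kind. This contradicts Proposition~\ref{comparison}. Hence $m(X'_{-1})=m(X'_0)=0$, and subadditivity at $X'_0$ gives $m(E')=0$.
\end{proof}

For anchors of the second kind only part (1) is available. To use it we move the kernel of the anchor back along the orbit, by at least three steps but by a bounded number.

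\begin{proposition}\label{move-back}
There is an absolute constant $k_0$ with the following property. Let $f:E\to X$ be an anchor with kernel $\iota:K\to E$, and let $V$ be an indecomposable summand of $e(X)$. Then for some $k$ with $3\le k\le k_0$ there are an irreducible surjection $g:X_{-k}\to V_{1-k}$ and an injection $\xi:K\to X_{-k}$ such that
\begin{enumerate}
\item $g\xi=0$, and
\item $y\xi$ extends to $E$ for every morphism $y$ from $X_{-k}$ to an indecomposable module outside $\calS(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the quotient
$$F(Y)=H(Y,X_{-1})/f_{-1}H(Y,E_{-1})$$
of $\oQ_{f_{-1}}(Y)$, and put $n=|F(-)|$. By Proposition~\ref{dichotomy}(1), we may regard $DF$ as a subfunctor of $\Hom(K,-)/\Hom(E,-)\iota$. It vanishes on the indecomposable modules outside $\calS(X)$.

We have $n(X_{-2})\le h(1)\le\mu(1)$, and $n(X_{-1-s})\ge c(s)$ by \eqref{cokernel-bound}. Choose an absolute constant $q\ge1$ with $\epsilon(1+\epsilon)^q>2j$. Lemma~\ref{flux}, with $t=1+qj$, gives an $s$ with $2\le s\le qj+j+2$ and $c(s)>\mu(1)$. Thus $n(X_{-1-s})>n(X_{-2})$, and so $n(X_t)>n(X_{t+1})$ for some $t$ with $-1-s\le t\le-3$.

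By Lemma~\ref{functors}(2), $n$ is subadditive at every module of $\calS(X)$ other than $E_0$. Since $t\le-3$, Lemma~\ref{branch} applies, with $V$ in place of $E$, and gives
$$\big(n(X_{t-1})-n(V_t)\big)+\big(n(X_t)-n(V_{t+1})\big)\ge n(X_t)-n(X_{t+1})>0.$$
Hence $n(X_{-k})>n(V_{1-k})$ for $k=-t$ or $k=1-t$. We have $3\le k\le k_0$, where $k_0=qj+j+4$.

Let $g':X_{-k}\to V_{1-k}$ be irreducible. Comparing lengths, we see that $DF(g')$ has a non-zero element in its kernel. Represent it by $\xi:K\to X_{-k}$. Then (2) holds, because $DF$ is a subfunctor that vanishes outside $\calS(X)$. Moreover $\xi$ does not extend to $E$, so $\iota=u\xi$ for some $u:X_{-k}\to E$, and $\xi$ is injective. Finally $g'\xi=v\iota$ for some $v:E\to V_{1-k}$.

The morphism $u$ is not an isomorphism, since $X$ and $E$ lie in different orbits. Nor is $v$, since $V$ and $E$ are summands of $e(X)$ and $k\ne1$. So $g=g'-vu$ is irreducible, and $g\xi=0$. Having a non-zero kernel, $g$ is surjective.
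\end{proof}

\begin{theorem}\label{hub-count}
Let $X^1,\ldots,X^p$ be interior hubs for which the sets $\calS(X^a)$ are pairwise disjoint. Then $p\le2|Z|$, where
$$Z=\tau J\oplus\tau^2J\oplus\cdots\oplus\tau^{k_0+1}J.$$
\end{theorem}

\begin{proof}
Replacing each $X^a$ by a translate, choose anchors $f^a:E^a\to X^a$. Let $K^a$ be the kernel of $f^a$ and take $0\ne\kappa^a\in\Soc K^a$. We use the following observation.
\begin{itemize}
\item[$(*)$] If $Y$ is stable and $\oO_{f^a}(Y)=0$, then every morphism $E^a\to Y$ kills $\kappa^a$.
\end{itemize}
Indeed, such a morphism is the sum of one that factors through $f^a$ and one that factors through an injective module $I$. Every morphism $I\to Y$ kills $\Soc I$, since $Y$ has no injective summand.

Consider first the anchors of the first kind. For two of them, with $a\ne b$, Proposition~\ref{delay}(2) and $(*)$ show that every morphism $E^a\to E^b$ kills $\kappa^a$. By Proposition~\ref{test}, some morphism $K^a\to\tau J$ does not extend to $E^a$. By Proposition~\ref{counting} there are at most $|\tau J|$ such anchors.

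Now let $f^a$ be of the second kind. As $X^a$ is interior, $e(X^a)$ has an indecomposable summand $V^a$ with $|X^a_1|<|V^a_2|$. Apply Proposition~\ref{move-back} to obtain $k_a$, $g^a$ and $\xi^a$. Then $x^a=\xi^a(\kappa^a)$ is a non-zero element of the kernel of $g^a$. The translate $g^a_{k_a+1}:X^a_1\to V^a_2$ is injective. So by Proposition~\ref{test}, some morphism from the kernel of $g^a$ to $Z$ does not extend to $X^a_{-k_a}$.

Let $f^b$ be another anchor of the second kind, and let $y:X^a_{-k_a}\to X^b_{-k_b}$ be any morphism. By Proposition~\ref{move-back}(2), $y\xi^a$ extends to a morphism $y':E^a\to X^b_{-k_b}$. Since $k_b\ge3$, Proposition~\ref{delay}(1) and $(*)$ give $y(x^a)=y'(\kappa^a)=0$. Proposition~\ref{counting}, applied to the $g^a$, shows that there are at most $|Z|$ anchors of the second kind.
\end{proof}

\section{The shapes of components}

We say that a valued graph is \textit{finitely branched} if deleting finitely many vertices leaves a finite, possibly empty, disjoint union of copies of $A_\infty$ with trivial valuations. The \textit{infinite Dynkin diagrams} are $A_\infty$, $A_\infty^\infty$, $B_\infty$, $C_\infty$ and $D_\infty$, as in \cite{HPR}. A \textit{ray at a hub} is a path $y_0,y_1,\ldots$ of distinct vertices of $\Delta$ such that $y_0$ is an orbit of hubs and $\alpha(y_i)=2$ for all $i\ge1$.

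\begin{theorem}\label{shape}
There is an absolute constant $N$ such that the following hold for every artin algebra $\Lambda$, of length $\ell$.
\begin{enumerate}
\item If $\ZZ\Delta$ is a stable component of the Auslander-Reiten quiver of $\Lambda$, then $\Delta$ is finitely branched.
\item Consider the stable components $\ZZ\Delta$ for which $\Delta$ is infinite and is not an infinite Dynkin diagram. In each of them, all but finitely many orbits lie on rays at hubs. Taken together, these components have at most $\ell^N$ rays at hubs, and at most $\ell^N$ orbits with $\alpha\ge3$.
\end{enumerate}
\end{theorem}

\begin{proof}
There is nothing to prove for finite $\Delta$, so we consider only infinite ones.

We start by counting orbits of hubs. By Theorem~\ref{hub-count} there is a maximal family of interior hubs with the sets $\calS(X)$ pairwise disjoint. By Lemma~\ref{elementary}(1) it has at most $2|Z|\le2\ell^{2k_0+4}$ members. Every orbit of interior hubs lies within distance $12$ of a member of the family, and a ball of radius $12$ has at most $\ell^{61}$ vertices, since $\alpha\le\ell^5$. At most $2\ell$ orbits are not interior. The total number of orbits of hubs is therefore bounded by a fixed power of $\ell$.

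Next, let $y_{i-1}$ be a vertex of $\Delta$ with $\alpha\ge2$, and let $y_i$ be a neighbor that is not a hub. By Lemma~\ref{hub-or-fork}, one of the following holds:
\begin{enumerate}
\item[(a)] $\alpha(y_i)=1$;
\item[(b)] $\alpha(y_i)=2$ and both summands lie in $y_{i-1}$;
\item[(c)] $y_i$ is a fork, and its neighbors other than $y_{i-1}$ are adjacent only to $y_i$;
\item[(d)] $\alpha(y_i)=2$ and $y_i$ has exactly one further neighbor $y_{i+1}$.
\end{enumerate}
Only in case (d) does the graph continue, and then we can repeat the argument unless $y_{i+1}$ is a hub.

Suppose that $\Delta$ has no hub. On an infinite path of distinct vertices, every vertex after the second has two neighbors with $\alpha\ge2$, so it is not a fork and has $\alpha=2$. We walk back along this path and continue for as long as (d) holds. If we never stop then $\Delta=A_\infty^\infty$. If we stop at (a) then $\Delta=A_\infty$. If we stop at (b) or (c) then $\Delta$ is $B_\infty$, $C_\infty$ or $D_\infty$. All of these are finitely branched.

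Suppose that $\Delta$ has a hub, and delete all the hubs. Each remaining connected piece is adjacent to a hub, so the number of pieces is at most $\ell^5$ times the number of hubs. Walking into a piece from a hub, we see that it is either finite with at most one fork, or is the part $y_1,y_2,\ldots$ of a ray at a hub. This proves both statements.
\end{proof}

\begin{corollary}\label{orbit-graph}
Let $\calC$ be any component of the Auslander-Reiten quiver of an artin algebra. Then the orbit graph of $\calC$ is a finite graph with finitely many rays attached. In all but finitely many $\tau$-orbits of $\calC$, the Auslander-Reiten sequences have exactly two indecomposable middle terms.
\end{corollary}

\begin{proof}
There are only finitely many non-stable orbits, since each contains a projective or an injective module. By Lemma~\ref{elementary}(2), only finitely many stable orbits are adjacent to them. So $\calC$ contains finitely many stable components. Each of these is finite, or a tube, or is covered by Theorem~\ref{shape}(1).
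\end{proof}

Crawley-Boevey and Ringel \cite{CBR} proved that if $\Delta$ is an infinite, connected, locally finite, symmetrizable valued quiver without oriented cycles, and $\Delta$ is finitely branched, then $\ZZ\Delta$ is a regular component for some artin algebra. Their theorem and ours together give a classification.

\begin{corollary}\label{classification}
Let $\Delta$ be an infinite, connected, locally finite valued quiver without oriented cycles. Then $\ZZ\Delta$ is a regular Auslander-Reiten component of some artin algebra if and only if $\Delta$ is symmetrizable and finitely branched.
\end{corollary}

\begin{proof}
Sufficiency is the theorem of Crawley-Boevey and Ringel. For necessity, the lengths $|\End(X)/\rad\End(X)|$ are constant on stable orbits and symmetrize the valuation, and $\Delta$ is finitely branched by Theorem~\ref{shape}.
\end{proof}

\section{Modules of the same length}

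Liu and Schulz \cite{LS} found a symmetric algebra with a non-periodic $\tau$-orbit of modules of bounded length. We show that among regular components this phenomenon is confined to one shape. For the infinite Dynkin diagrams other than $A_\infty$ the result is due to Marmolejo and Ringel \cite{MR}, and we include the short argument. The new case is that of a component with a hub.

We use the Harada-Sai lemma \cite[VI.1]{ARS}: a composite of $2^b-1$ non-isomorphisms between indecomposable modules of length at most $b$ is zero. A composite of irreducible morphisms along a sectional path is non-zero \cite{BS}. Hence lengths tend to infinity along any infinite sectional path, whether it starts or ends at a given module.

\begin{theorem}\label{lengths}
If a regular Auslander-Reiten component of an artin algebra contains infinitely many modules of the same length, then it has shape $\ZZ A_\infty$.
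\end{theorem}

\begin{proof}
We show that every other regular component has only finitely many modules of each length. A tube is a union of finitely many infinite sectional paths, so we may assume that the component is $\ZZ\Delta$. By Lemma~\ref{elementary}(1), for any two modules $V,W$ in it the ratios $|V_t|/|W_t|$ are bounded independently of $t$.

Suppose that $\Delta$ is finite and that some length occurs infinitely often. Then infinitely many of the sections $\{t\}\times\Delta$ consist of modules of length at most a fixed $b$. By duality we may assume that this happens for infinitely many $t>0$. The minimal left almost split morphisms in the component are injective, so there are arbitrarily long non-zero composites of irreducible morphisms starting in $\{0\}\times\Delta$. A long enough one passes through $2^b$ of these sections, contrary to the Harada-Sai lemma.

Suppose that $\Delta$ is infinite and has a hub, and let $y_0,y_1,\ldots$ be a ray at a hub. Label the modules in these orbits as $M(u,v)$ with $u\le v$, so that $M(u,v)$ lies in $y_{v-u}$ and, for $u<v$, we have Auslander-Reiten sequences
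$$0\to M(u,v)\to M(u+1,v)\oplus M(u,v+1)\to M(u+1,v+1)\to0.$$
These show that $|M(u,v)|=a(u)+b(v)$ for certain functions $a,b:\ZZ\to\ZZ$.

Fixing one variable gives a sectional path, so $a(u)\to+\infty$ as $u\to-\infty$, and $b(v)\to+\infty$ as $v\to+\infty$. By Proposition~\ref{eventually}(1), the irreducible morphism $M(u,u+1)\to M(u+1,u+1)$ is injective for large $u$, so that $a(u+1)>a(u)$. The dual of a hub is a hub for the opposite algebra, so likewise $b(v)>b(v+1)$ for all sufficiently negative $v$. Thus $a$ and $b$ tend to $+\infty$ in both directions, and the ray carries only finitely many modules of each length.

By Theorem~\ref{shape} there are finitely many such rays and at least one, and they contain all but finitely many orbits. The lengths in each remaining orbit are comparable with those in $y_0$, so they also tend to infinity in both directions.

Finally, if $\Delta=A_\infty^\infty$ then $|M(u,v)|=a(u)+b(v)$ on all of $\ZZ^2$, and sectional paths alone show that $a$ and $b$ tend to $+\infty$ in both directions. For $B_\infty$, $C_\infty$ and $D_\infty$, reflect the diagram in its end, using the direct sum of the two leaf summands as the central term when there is a fork. The lengths then form an additive function on $\ZZ A_\infty^\infty$, and the same argument applies. The leaf orbits are dealt with by comparing lengths as before.
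\end{proof}

\section{The connection with the bounded derived category}

Let $\Lambda$ be a finite dimensional algebra of finite global dimension over a field $k$. For an indecomposable object $X$ of $D^b(\Lambda)$, let $\alpha(X)$ be the number of indecomposable summands in the middle term of the Auslander-Reiten triangle ending at $X$. By an \textit{extended orbit} we mean an orbit of indecomposable objects under the group generated by $\tau$ and the shift.

\begin{theorem}\label{derived}
Let $\calC$ be a component of the Auslander-Reiten quiver of $D^b(\Lambda)$, and let $N$ be the constant of Theorem~\ref{shape}.
\begin{enumerate}
\item The objects of $\calC$ with $\alpha\ge3$ lie in finitely many extended orbits. If $\calC$ meets infinitely many extended orbits, they lie in at most $(2\dim\Lambda)^N$ of them.
\item If $\calC[n]\ne\calC$ for all $n\ne0$, then the orbit graph of $\calC$ is a finite graph with finitely many rays attached.
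\end{enumerate}
\end{theorem}

\begin{proof}
Let $T=\Lambda\ltimes D\Lambda$ be the trivial extension, graded with $D\Lambda$ in degree $1$. It is self-injective, of dimension $2\dim\Lambda$. By \cite{Hap}, $D^b(\Lambda)$ is equivalent to the stable category of graded $T$-modules, and on objects the shift of grading corresponds to $\tau[2]$ or its inverse. By \cite{GG}, forgetting the grading preserves indecomposable modules and Auslander-Reiten sequences, and two indecomposable graded modules become isomorphic exactly when they differ by a shift of grading.

Thus $\calC$ maps into a stable component $\overline\calC$ for $T$, and the map preserves $\alpha$. If two objects have images in the same $\tau$-orbit, they differ by some $\tau^i[2n]$. Part (1) now follows from Theorem~\ref{shape}, since $\overline\calC$ is finite, a tube or of the form $\ZZ\Delta$, and an infinite Dynkin diagram has at most one vertex with $\alpha\ge3$.

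Under the hypothesis of (2), an extended orbit meets $\calC$ in at most one $\tau$-orbit. So the orbit graph of $\calC$ is connected and locally finite, and all but finitely many of its vertices have at most two neighbors. Such a graph is a finite graph with finitely many rays attached.
\end{proof}

The shift cannot be left out of this statement. For algebras with radical square zero, Bautista and Liu \cite{BL} describe components whose orbit graph is an infinite cyclic cover of a finite graph.

\begin{corollary}\label{posets}
Let $\calP$ be a poset with $n$ elements, and let $\calC$ be a component of the Auslander-Reiten quiver of $D^b(k\calP)$. Up to $\tau$ and shift, $\calC$ has only finitely many Auslander-Reiten triangles with more than two indecomposable middle terms. If $\calC$ meets infinitely many extended orbits, it has at most $(n^2+n)^N$ of them.
\end{corollary}

\begin{proof}
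The algebra $k\calP$ has finite global dimension, and its dimension is at most $n(n+1)/2$.
\end{proof}

\begin{example}
Suppose that $\calP$ has a clamped interval $[a,b]$, in the sense of \cite{DPW2}, whose interior is an antichain with $t$ elements. By \cite[Proposition 4.1 and Corollary 2.4]{DPW2}, the Auslander-Reiten triangle in $D^b(k\calP)$ ending at the constant representation on $[a,b)$ has $t+1$ indecomposable middle terms. For $t\ge2$ its component therefore branches. The results of \cite{DPW2} describe the part of this component that is copied from the interval. Theorem~\ref{derived} describes the remainder, whatever the rest of $\calP$ may be: up to shift, the orbit graph continues as a finite graph and then as finitely many unbranched rays, if it continues indefinitely at all.
\end{example}

\end{document}
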